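\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\WP}{\mathrm{WP}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[From the Weil--Petersson flow to the Teichm\"uller flow]{Anti-de Sitter structures deform the Weil--Petersson flow into the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
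The area of the maximal surface is a Hamiltonian on the space of globally hyperbolic maximal anti-de Sitter structures on $\Sigma\times\R$, where $\Sigma$ is closed of genus at least two. We show that its level sets define complete smooth Finsler metrics on Teichm\"uller space, which run from the Weil--Petersson metric to the Teichm\"uller metric. Each of them has unique geodesics, strictly convex length functions and an ergodic geodesic flow on moduli space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a closed oriented surface of genus at least two, with Teichm\"uller space $\T$. Mess \cite{Mess} showed that a globally hyperbolic maximal compact (GHMC) anti-de Sitter structure on $\Sigma\times\R$ amounts to a pair of hyperbolic metrics $(h_l,h_r)$. Krasnov and Schlenker \cite{KS} described the same structure by a point $(X,q)\in T^*\T$, which records the conformal class and the second fundamental form of its maximal surface. Tamburelli \cite{Tam} extended both descriptions to differentials with double poles, which occur at infinity in the cotangent bundle of moduli space.

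The space $T^*\T$ also carries two classical dynamical systems, the Teichm\"uller and Weil--Petersson geodesic flows. Both have unique geodesics and both are ergodic on moduli space \cite{Masur,Veech,BMW}, but the proofs have little in common. The first metric is complete and not smooth, and is studied through flat surfaces. The second is smooth and not complete, and is studied through its curvature.

In this paper we show that these flows are the two ends of a single Hamiltonian system on the space of anti-de Sitter structures, and that the basic theorems hold at every energy. Put $\kappa=2\pi|\chi(\Sigma)|$ and
\[
H(X,q)=(\text{area of the maximal surface})-\kappa .
\]
This function is non-negative and vanishes exactly on Fuchsian structures. We denote by $\Phi_t$ its Hamiltonian flow for the canonical symplectic form, which is also the symplectic form of three-dimensional gravity \cite{Mon89,SS}. For $E>0$ and $\xi\in T_X\T$ set
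\[
F_E(\xi)=\max\{\langle q,\xi\rangle \ |\ H(X,q)\le E\}.
\]

\begin{main}\label{A}
The Hessian of $H$ along the fibres of $T^*\T$ is positive definite. Each $F_E$ is a smooth, strongly convex, complete Finsler metric, invariant under the mapping class group, whose geodesics are the projections of the orbits of $\Phi_t$ in $\{H=E\}$. It is related to the Teichm\"uller norm by
\[
\|\cdot\|_T\ \le\ \frac{F_E}{E}\ \le\ \Big(1+\frac{\kappa}{E}\Big)\|\cdot\|_T ,
\]
and $F_E/\sqrt E$ decreases to the Weil--Petersson norm, locally uniformly, as $E\to0$.
\end{main}

A geodesic of $F_E$ is thus a path of anti-de Sitter manifolds. Wolpert's convexity theorem \cite{Wol87} extends to their holonomies.

\begin{main}\label{B}
For every essential closed curve $\gamma$, the lengths $\ell_\gamma(h_l)$ and $\ell_\gamma(h_r)$ have positive second derivative along every non-constant orbit of $\Phi_t$.
\end{main}

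We then prove the analogue of Teichm\"uller's theorem and identify the limits of the flow. Below, scalars act on the fibres of $T^*\T$.

\begin{main}\label{C}
The metric $F_E$ has no conjugate points, and any two points of $\T$ are joined by exactly one geodesic. Moreover, for $q\neq0$,
\begin{enumerate}[i)]
\item as $s\to0$, $s^{-1}\Phi_{t/2s}(X,sq)$ converges to the Weil--Petersson geodesic flow, wherever the latter is defined;
\item as $s\to\infty$, $s^{-1}\Phi_t(X,sq)$ converges to the Teichm\"uller geodesic flow.
\end{enumerate}
Both limits are locally uniform in $(t,X,q)$.
\end{main}

Our main result joins the theorem of Masur and Veech to that of Burns, Masur and Wilkinson.

\begin{main}\label{D}
For every $E>0$, the moduli space of GHMC anti-de Sitter structures with $H=E$ has finite Liouville volume. The geodesic flow of $F_E$ on it is ergodic, and its Lyapunov exponents transverse to the flow are non-zero almost everywhere.
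\end{main}

The Weil--Petersson translation length of a pseudo-Anosov class is comparable to the hyperbolic volume of its mapping torus \cite{Brock}, while the Teichm\"uller translation length is its entropy. As an application, we connect these invariants.

\begin{main}\label{E}
A pseudo-Anosov class $\psi$ preserves exactly one geodesic of $F_E$. Let $L_E(\psi)$ be its translation length. Then $L_E(\psi)/\sqrt E$ decreases to the Weil--Petersson translation length as $E\to0$, and $L_E(\psi)/E$ decreases to the entropy as $E\to\infty$.
\end{main}

Up to constants, $H$ is Moncrief's time-dependent Hamiltonian \cite{Mon89} frozen at the maximal slice. Its vector field appears in holography in \cite{BLS}, and for a different symplectic form it generates the periodic landslide flow \cite{BMS}. The closest results that we know are Hamenst\"adt's measurable comparison of the two classical flows \cite{Ham} and the interpolation between Wolf's and Teichm\"uller's coordinates in \cite{MD}.

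We borrow from Moncrief \cite{Mon08} the idea that the energy of harmonic maps solves a Hamilton--Jacobi equation. We use two such solutions through each point to reduce the Jacobi equation of $\Phi_t$ to a computation on a fixed Riemann surface. The term that plays the role of curvature turns out to be a sum of squares (Proposition \ref{prop:R}). This gives an invariant cone field, to which we apply the methods of Wojtkowski \cite{Woj} and Katok--Burns \cite{KB}. As in \cite{BMW}, non-compactness is handled by the theory of Katok and Strelcyn. We treat closed surfaces only; the corresponding statements for the regular structures of \cite{Tam} are left open.

\subsection*{Outline of the paper}
Section \ref{sec:back} collects the background. In Section \ref{sec:var} we differentiate $H$ along the fibres, and in Section \ref{sec:lin} we linearise the flow. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Section \ref{sec:geo}, Theorem \ref{D} in Section \ref{sec:erg}, and Theorem \ref{E} in Section \ref{sec:app}.

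\section{Background material}\label{sec:back}

Let $n=\dim_\R\T$. We identify $T_X^*\T$ with the space of holomorphic quadratic differentials $q=\varphi\,dz^2$ by $\langle q,[\mu]\rangle=\Re\int\varphi\mu\,dxdy$. The Teichm\"uller norm is dual to $\|q\|_1=\int|\varphi|\,dxdy$. The Weil--Petersson norm is dual to the $L^2$-norm $\|q\|_{\WP}$ of the hyperbolic metric. We refer to \cite{Hub,Tro} for classical Teichm\"uller theory.

\subsection{Maximal surfaces}
For $(X,q)\in T^*\T$ there is a unique conformal metric $g=e^{2u}|dz|^2$ satisfying the Gauss equation
\begin{equation}\label{eq:gauss}
4u_{z\bar z}=e^{2u}-|\varphi|^2e^{-2u},
\end{equation}
and it depends smoothly on $(X,q)$. The pair $(g,\Re q)$ is the embedding data of the maximal surface of the corresponding GHMC manifold \cite{KS}. Put $\nu=\varphi e^{-2u}$ and $\lambda=|\nu|$, so that $g$ has curvature $-1+\lambda^2$. By the maximum principle, $\lambda<1$ and $g$ dominates the hyperbolic metric of $X$. Unless otherwise indicated, integrals, gradients and Laplacians refer to $g$. Gauss--Bonnet gives $H=\int\lambda^2$, while $\|q\|_1=\int\lambda$. Hence
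\begin{equation}\label{eq:compare}
\|q\|_1-\kappa\le H\le\|q\|_1,\qquad H\le\|q\|^2_{\WP}.
\end{equation}
Multiplying $q$ by a unit complex number changes neither $g$ nor $H$.

\subsection{Harmonic maps}
The metric
\[
W_X(q)=(1+\lambda^2)g+2\Re q
\]
is hyperbolic, and the identity $X\to W_X(q)$ is harmonic with Hopf differential $q$. The map $W_X:T_X^*\T\to\T$ is a diffeomorphism \cite{Wolf89}. The metrics $h_l$ and $h_r$ are $W_X(\pm iq)$ \cite{KS}.

Let $J$ be a complex structure with Beltrami coefficient $\mu$ relative to $X$. The energy of the identity with respect to $J$ and a symmetric tensor $k=k_1|dz|^2+2\Re(k_2dz^2)$ is
\begin{equation}\label{eq:energy}
\En(J,k)=\int\frac{k_1(1+|\mu|^2)-4\Re(k_2\mu)}{1-|\mu|^2}\,dxdy .
\end{equation}
For a hyperbolic metric $h$, let $\En_h(X')$ be the minimum of $\En(J,h)$ over the representatives $J$ of $X'\in\T$. The minimiser is the unique representative for which the identity is harmonic, and it depends smoothly on $(X',h)$. The function $\En_h$ is proper, locally uniformly in $h$ \cite{Tro}. By \eqref{eq:energy},
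\begin{equation}\label{eq:HJ0}
\En_h(X)=2H(X,q)+\kappa,\qquad d_X\En_h=-4q\qquad\text{if } h=W_X(q).
\end{equation}

\subsection{Moving frames}\label{sec:frames}
Put $\theta=e^udz$, $\sigma=\bar\nu\bar\theta$ and $\omega=\partial u-\bar\partial u$. Globally, $\theta$ and $\sigma$ are one-forms with values in a Hermitian line bundle with connection $\nabla=d+\omega$. They satisfy
\begin{equation}\label{eq:frame}
d^\nabla\theta=d^\nabla\sigma=0,\qquad\theta\wedge\bar\sigma=0,\qquad d\omega=-\tfrac12(\theta\wedge\bar\theta+\sigma\wedge\bar\sigma).
\end{equation}
Conversely, these equations say that $q=\theta\bar\sigma$ is holomorphic and that $g=|\theta|^2$ solves \eqref{eq:gauss}. Holomorphic quadratic differentials form a vector bundle, and the linearised Gauss equation is uniquely solvable. Therefore the tangent vectors to $T^*\T$ are the solutions of the linearisation of \eqref{eq:frame}, modulo infinitesimal diffeomorphisms and rotations of the bundle.

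For a constant $\zeta$ with $|\zeta|=1$, the form $e=\theta+\zeta\sigma$ is a coframe of $W_X(\bar\zeta q)$. The holonomy of this metric is that of the flat connection
\[
\mathbb A=[e,\omega]:=\frac12\begin{pmatrix}\omega&e\\ \bar e&-\omega\end{pmatrix}.
\]
An infinitesimal gauge transformation $\Xi=[Y,i\rho]$, with $\rho$ real, acts by $d\Xi+\mathbb A\Xi-\Xi\mathbb A$, that is
\begin{equation}\label{eq:gauge}
\delta e=\nabla Y-i\rho e,\qquad\delta\omega=i\,d\rho-\tfrac12(Y\bar e-\bar Ye).
\end{equation}
It does not move the corresponding point of $\T$.

\section{Varying the maximal surface}\label{sec:var}

In this section $X$ is fixed and $q\ne0$. Let $Z$ be the vector field generating $q\mapsto e^sq$, and let $L=-\Delta+2(1+\lambda^2)$. Define the lapse $N$ by $LN=2$, and put
\[
m=1-N,\qquad\tau=2N-1 .
\]
Since $Lm=2\lambda^2$ and $L\tau=2(1-\lambda^2)$, both $m$ and $\tau$ are positive. We will also use the equation of $N$ in the form
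\begin{equation}\label{eq:N}
\tfrac12\Delta N=-\tfrac12\Delta m=N\lambda^2-m .
\end{equation}

For $p\in T_X^*\T$, we write $p$ also for its coefficient with respect to $\theta^2$. Define $w=a+ib$ and $r$ by
\begin{equation}\label{eq:w}
Lw=2\bar\nu p,\quad r=p-w\nu,\qquad\text{so that}\quad-\tfrac12\Delta w+w=\bar\nu r .
\end{equation}
For $p=q$ we get $w=m$ and $r=N\nu$. Away from the zeros of $q$ we write $\bar\nu r=\lambda(r_1+ir_2)$. Consider the quadratic form
\begin{equation}\label{eq:K}
\cK(p,p)=\int|r|^2+|w|^2+\tfrac12|\nabla w|^2 ,
\end{equation}
which is Hitchin's $L^2$-metric up to a constant (compare \cite{DN}). Equation \eqref{eq:w} says that $w$ minimises this integral for the given $p$. It follows that
\begin{equation}\label{eq:K2}
\cK(p,p')=\Re\int\bar rp',\qquad\tfrac12\int|p|^2\le\cK(p,p)\le\int|p|^2 .
\end{equation}
Let $\cA$ be the Hessian of $H$ on the vector space $T_X^*\T$, and let $\cB=\cK+Z\cK$, where the derivative $Z\cK$ is taken with the differential $p$ fixed.

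\begin{lemma}\label{lm:var}
We have $dH(p)=2\cK(q,p)$ and
\begin{align*}
\tfrac12\cA(p,p)&=\int Nr_1^2-2N\lambda r_1a+(2m-N\lambda^2)a^2+N(r_2+\lambda b)^2,\\
\cB(p,p)&=\int\tau(|r|^2-|w|^2)-\tfrac12|\nabla w|^2 .
\end{align*}
In particular $H<ZH<2H$, $\cA\le4\cK$ and $\cB\le\cK$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:gauss} along $q+tp$ gives $\dot u=a$ and
\[
L\ddot u=2|p|^2-8a\Re(\bar\nu p)-4(1-\lambda^2)a^2 .
\]
Since $LN=2$, we obtain $\dot H=\int2a=2\int N\Re(\bar\nu p)=2\cK(q,p)$ and
\[
\ddot H=\int4a^2+NL\ddot u=\int2N|p|^2-8Na\Re(\bar\nu p)+4(m+N\lambda^2)a^2 .
\]
Substituting $p=r+w\nu$ yields the formula for $\cA$.

If the differential $p$ is $\dot\varphi\,dz^2$, the first two terms of \eqref{eq:K} have density $|\dot\varphi-w\varphi|^2e^{-2u}+|w|^2e^{2u}$, and the third is conformally invariant. As $w$ is a minimiser, we may differentiate with $w$ fixed. From $Zu=m$ and $Z\varphi=\varphi$ we get
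\[
Z\cK=\int-2m|r|^2+2m|w|^2-2\Re(\bar rw\nu)=-\int2m|r|^2+2N|w|^2+|\nabla w|^2,
\]
where the last step uses \eqref{eq:w}. This gives the formula for $\cB$, and $\cB\le\cK$. The integrand of $\frac12\cA$ is at most $2|r|^2+2|w|^2$. Finally, $ZH=2\int N\lambda^2$ and $\frac12<N<1$.
\end{proof}

The next identity replaces the negativity of the Weil--Petersson curvature \cite{Tro,Wol86}.

\begin{prop}\label{prop:R}
The form $\cR=\cA-2\cB$ satisfies
\begin{multline*}
\tfrac12\cR(p,p)=\int m\Big(r_1-\frac{N\lambda a}{m}\Big)^2+\frac{m^2}{2}\Big|\nabla\frac am\Big|^2\\
+\int mr_2^2+\big(N+\tfrac12\big)|\nabla b|^2+3Nb^2 .
\end{multline*}
Thus $\cR\ge0$, and its kernel is $\R q$.
\end{prop}

\begin{proof}
We have $N-\tau=m$ and $2m+\tau=1$. By Lemma \ref{lm:var}, the terms of $\frac12\cA-\cB$ that involve $a$ and $r_1$ are
\begin{multline*}
\int mr_1^2-2N\lambda r_1a+(1-N\lambda^2)a^2+\tfrac12|\nabla a|^2\\
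=\int m\Big(r_1-\frac{N\lambda a}m\Big)^2+\Big(1-\frac{N\lambda^2}m\Big)a^2+\tfrac12|\nabla a|^2 .
\end{multline*}
By \eqref{eq:N}, the coefficient of $a^2$ on the right is $\Delta m/2m$. Integration by parts gives $\int|\nabla a|^2+a^2\Delta m/m=\int m^2|\nabla(a/m)|^2$, which proves the first line.

The remaining terms are
\[
\int mr_2^2+2N\lambda r_2b+(N\lambda^2+\tau)b^2+\tfrac12|\nabla b|^2 .
\]
By \eqref{eq:w} and \eqref{eq:N},
\[
\int2N\lambda r_2b=\int Nb(-\Delta b+2b)=\int N|\nabla b|^2+(2N+m-N\lambda^2)b^2 ,
\]
and $2N+m+\tau=3N$. This proves the identity. Its right-hand side vanishes exactly when $w=cm$ and $r=cN\nu$ for a real constant $c$, that is, when $p=cq$.
\end{proof}

\section{Description of the linearised flow}\label{sec:lin}

We work away from the zero section, in canonical coordinates $(x,q)$ associated with a chart of $\T$. The generator of $\Phi_t$ is $V_H=(H_q,-H_x)$. We view quadratic forms as symmetric matrices.

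Given $(X,q)$, put $h_\pm=W_X(\pm q)$ and $f_\pm=\pm\frac14\En_{h_\mp}$. By \eqref{eq:HJ0}, the graph of $df_\pm$ is the level set of the submersion $h_\mp:T^*\T\to\T$ through $(X,q)$, and on all of $\T$
\begin{equation}\label{eq:HJ}
H(\cdot,df_\pm)=\pm2f_\pm-\kappa/2 .
\end{equation}
Let $U_\pm(X,q)$ be the Hessian matrix of $f_\pm$ at $X$, and write
\[
U_\pm=\Gamma\pm G .
\]
For a tangent vector $v=(\xi,\delta q)$ we put $y=\delta q-\Gamma\xi$, and we call $v$ \emph{horizontal} if $y=0$. Neither $G$ nor $y$ depends on the chart. Differentiating \eqref{eq:HJ} gives $H_x+U_\pm H_q=\pm2q$, hence
\begin{equation}\label{eq:hor}
H_x=-\Gamma H_q,\qquad dH(v)=\langle y,H_q\rangle .
\end{equation}
In particular, $V_H$ is horizontal.

\begin{lemma}\label{lm:hor}
We have $G=\cK^{-1}$. The horizontal vector with $\xi=\cK p$ is represented by
\begin{equation}\label{eq:horvar}
\delta\theta=\bar r\bar\theta,\qquad\delta\sigma=w\theta+\nabla Y,\qquad\delta\omega=-\tfrac12(Y\bar\sigma-\bar Y\sigma),
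\end{equation}
where $Y$ is defined by $Y\bar\theta=-2\bar\partial w$.
\end{lemma}

\begin{proof}
The vertical vector $(0,p)$ has $\dot u=a$. After a rotation by the angle $b$, it varies $(\theta,\sigma,\omega)$ by $(w\theta,\bar r\bar\theta,\eta)$, where
\[
\eta=\partial\bar w-\bar\partial w=\tfrac12(Y\bar\theta-\bar Y\theta).
\]
So it varies the flat connection $[e_\pm,\omega]$, with $e_\pm=\theta\pm\sigma$, by $[w\theta\pm\bar r\bar\theta,\eta]$. On the other hand, \eqref{eq:horvar} varies this connection by
\[
\pm\Big([w\theta\pm\bar r\bar\theta,\eta]+\big[\nabla Y,-\tfrac12(Y\bar e_\pm-\bar Ye_\pm)\big]\Big),
\]
and the second summand is of the form \eqref{eq:gauge}. Hence both connections remain flat to first order. This gives the linearisation of all equations in \eqref{eq:frame} except $\theta\wedge\bar\sigma=0$. That one requires the $\theta$-component of $\delta\sigma$ to be $\bar\nu r$. This component is $w-\frac12\Delta w$, so the requirement is \eqref{eq:w}.

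Thus \eqref{eq:horvar} defines a tangent vector $v=(\xi,\delta q)$. Its Beltrami coefficient is $\bar r$, so $\xi=\cK p$ by \eqref{eq:K2}. We have seen that $dh_\pm(v)=\pm dh_\pm(0,p)$. Therefore $v\pm(0,p)$ is tangent to the level set of $h_\mp$, which means that $\delta q\pm p=U_\pm\xi$. Hence $\delta q=\Gamma\xi$ and $p=G\xi$.
\end{proof}

The formula $G=\cK^{-1}$ is related to Toledo's computation of the Levi form of the energy \cite{Tol}.

\begin{lemma}\label{lm:P}
The matrices $P_\pm=\pm(U_\pm-ZU_\pm)$ are positive definite, and $P_++P_-=2G\cB G$. Consequently $\cB$ and $\cA$ are positive definite.
\end{lemma}

\begin{proof}
Consider the metrics $h_s=W_X(\mp e^sq)$ as tensors on $\Sigma$. From $Zu=m$ we get $Zg=2mg$ and $Z(\lambda^2g)=2N\lambda^2g$. The terms in $\Re q$ cancel in
\[
k:=(\partial_sh_s-h_s)|_{s=0}=-\tau(1-\lambda^2)g .
\]
For $X'\in\T$, let $J'$ be the representative that minimises $\En(\cdot,h_0)$, and let $\mu'$ be its Beltrami coefficient. Since $J'$ is a minimiser and $\En$ is linear in its second variable,
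\[
(\partial_s\En_{h_s}-\En_{h_s})(X')|_{s=0}=\En(J',k)=-\int\tau(1-\lambda^2)\frac{1+|\mu'|^2}{1-|\mu'|^2}.
\]
At $X'=X$ we have $\mu'=0$. Taking Hessians there gives
\[
P_\pm(\xi,\xi)=\int\tau(1-\lambda^2)|d\mu'(\xi)|^2 .
\]
The Beltrami differential $d\mu'(\xi)$ represents $\xi$, so this is positive for $\xi\ne0$. By Lemma \ref{lm:hor}, $P_++P_-=2(G-ZG)=2G\cB G$. Finally $\cA=\cR+2\cB$.
\end{proof}

We now define
\[
Q(v)=\langle y,\xi\rangle,\qquad|v|_*^2=G(\xi,\xi)+\cK(y,y).
\]
By \eqref{eq:hor}, $Q(v+cV_H)=Q(v)$ whenever $dH(v)=0$.

\begin{prop}\label{prop:Q}
Along the linearised flow,
\[
\frac d{dt}Q(v)=\cA(y,y)+\cR(G\xi,G\xi),\qquad\Big|\frac d{dt}|v|_*^2\Big|\le10|v|_*^2 .
\]
In particular, $Q$ has positive derivative unless $v$ is a multiple of $V_H$.
\end{prop}

\begin{proof}
For a field $U$ of symmetric matrices, consider the Riccati expression
\[
\Ric(U)=V_HU+H_{xx}+H_{xq}U+UH_{qx}+U\cA U .
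\]
With $\Lambda=H_{qx}+\cA\Gamma$, the linearised Hamilton equations read
\begin{equation}\label{eq:jacobi}
\dot\xi=\Lambda\xi+\cA y,\qquad\dot y=-\Lambda^ty-\Ric(\Gamma)\xi .
\end{equation}
Differentiate \eqref{eq:HJ} twice. The term containing third derivatives of $f_\pm$ is the derivative of $U_\pm$ along $(H_q,U_\pm H_q)=V_H\pm2Z$. We obtain $\Ric(U_\pm)\pm2ZU_\pm=\pm2U_\pm$, that is, $\Ric(\Gamma\pm G)=2P_\pm$. The sum and the difference of these two equations are
\begin{align*}
-\Ric(\Gamma)&=G\cA G-P_+-P_-=G\cR G,\\
D:=V_HG+\Lambda^tG+G\Lambda&=P_+-P_- .
\end{align*}
The first, together with \eqref{eq:jacobi}, gives the formula for $\frac d{dt}Q$. By Proposition \ref{prop:R} and Lemma \ref{lm:P}, this derivative vanishes only if $y=0$ and $\xi\in\R\,\cK q=\R H_q$.

From \eqref{eq:jacobi} we also get
\[
\frac d{dt}|v|_*^2=D(\xi,\xi)-D(\cK y,\cK y)+2(\cA+\cR)(G\xi,y).
\]
The estimate follows because $\pm D\le2G\cB G\le2G$ and $0\le\cR\le\cA\le4\cK$.
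\end{proof}

We will need a bound on $\Gamma$. Recall that the harmonic Beltrami differentials $\mu$ on $X$ with $\|\mu\|_\infty<1$ form a holomorphic chart of $\T$ centred at $X$, the Ahlfors--Weill chart.

\begin{lemma}\label{lm:Gamma}
At the centre of this chart, $|U_\pm(\mu,\mu)|\le(2H+\kappa)\|\mu\|_\infty^2$.
\end{lemma}

\begin{proof}
The function $\En_{h_\mp}$ is bounded above by \eqref{eq:energy} with $k=h_\mp$, with equality at $\mu=0$. Comparing Hessians gives $\pm U_\pm(\mu,\mu)\le\int(1+\lambda^2)|\mu|^2$. The opposite bounds follow from $U_-\le U_+$.
\end{proof}

\section{Description of the geodesics}\label{sec:geo}

\subsection{The metrics}
\begin{proof}[Proof of Theorem \ref{A}]
Lemma \ref{lm:P} gives $\cA>0$ for $q\ne0$. Since $H=\int|\varphi|^2e^{-2u}dxdy$, the function $s^{-2}H(X,sq)$ extends smoothly to $s=0$ with value $\|q\|^2_{\WP}$. So $\cA>0$ also for $q=0$, and $F_E/\sqrt E$ converges locally uniformly to the Weil--Petersson norm.

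In each fibre, $\{H\le E\}$ is therefore a smooth, strongly convex body, and $F_E$ is its support function. By \eqref{eq:compare} it lies between the $L^1$-balls of radii $E$ and $E+\kappa$. This gives the comparison with $\|\cdot\|_T$, and hence completeness. From $H<ZH<2H$ we get
\begin{equation}\label{eq:mono}
\sqrt s\,F_E\le F_{sE}\le sF_E\qquad(s\ge1),
\end{equation}
which is the monotonicity. Finally, $\{H=E\}$ is the unit cotangent bundle of $F_E$. Thus $\Phi_t$ is the geodesic flow on it, run at speed $\langle q,H_q\rangle=ZH\in(E,2E)$.
\end{proof}

\subsection{Convexity of lengths}
The computation below extends the Weil--Petersson Hessian formulas of \cite{Wol87,Wolf12}.

\begin{proof}[Proof of Theorem \ref{B}]
The vector $V_H$ is the horizontal vector associated with $p=2q$. After a time-dependent diffeomorphism and rotation, the frames along an orbit therefore evolve by \eqref{eq:horvar}, with
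\[
\dot\theta=2N\sigma,\qquad\dot\sigma=2m\theta+\nabla Y,\qquad Y\bar\theta=4\bar\partial N .
\]
Take $e=\theta+i\sigma$ and $\mathbb A=[e,\omega]$; the other metric is treated by replacing $i$ with $-i$. Comparing with \eqref{eq:gauge}, we find that $\dot{\mathbb A}$ is the sum of $\Theta=[2i\theta,0]$ and the gauge variation generated by $\Xi=[iY,2iN]$. Remove the latter by a time-dependent gauge transformation equal to the identity at $t=0$. The resulting path $\mathbb B$ of connections has the same holonomies up to conjugacy, and at $t=0$
\[
\dot{\mathbb B}=[2i\theta,0],\qquad\ddot{\mathbb B}=\dot\Theta+\Xi\Theta-\Theta\Xi=[-4N(\theta-i\sigma),\ast].
\]

Represent $\gamma$ by its geodesic for $|e|^2$ at $t=0$, with arclength $s$. Trivialise the line bundle so that $e(\gamma')=1$; then $\omega(\gamma')=0$. Put $\alpha=\theta(\gamma')$, $\beta=i\sigma(\gamma')$ and
\[
j=|\alpha|^2-|\beta|^2=(1-\lambda^2)|\alpha|^2>0 .
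\]
Since $\alpha+\beta=1$, we have $\Re(\alpha-\beta)=j$ and $\Im(2i\alpha)=1+j$. After a constant change of basis, parallel transport of $\mathbb B$ along $\gamma$ is the linear system with real matrix $\frac12\left(\begin{smallmatrix}A&B_1\\B_2&-A\end{smallmatrix}\right)$, where
\[
A=1+t\Re(2i\alpha)-2t^2Nj+O(t^3),\qquad B_1,B_2=t(1+j)+O(t^2).
\]
The expanding eigenline is spanned by $(1,z)$, where $z$ is the small periodic solution of $2z'=B_2-2Az-B_1z^2$. Its eigenvalue gives $\ell_\gamma=\oint(A+B_1z)\,ds$. Write $z=\frac t2z_1+O(t^2)$, so that $z_1'+z_1=1+j$. Then $\oint(1+j)z_1=\oint z_1^2$ and $\oint z_1=\oint(1+j)$. Therefore
\[
\ddot\ell_\gamma=\oint(z_1^2-4Nj)\,ds=\oint\big((z_1-2)^2+4mj\big)\,ds>0 .\qedhere
\]
\end{proof}

\subsection{Uniqueness of geodesics and limits of the flow}
\begin{proof}[Proof of Theorem \ref{C}]
A pair of conjugate points gives a vertical vector $v\neq0$ with $dH(v)=0$, such that $d\Phi_t(v)+cV_H$ is vertical for some $t>0$ and $c\in\R$. Then $Q(v)=Q(d\Phi_tv)=0$, contrary to Proposition \ref{prop:Q}. So the exponential map of $F_E$ at any point is a local homeomorphism.

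We claim that it is proper. Let $\ell$ be the total $h_l$-length of a filling system of curves. This is a proper function on $\{H=E\}$: a bound on $\ell$ confines $h_l$ to a compact set, and then $\En_{h_l}(X)=2E+\kappa$ confines $X$. Consider orbit segments whose endpoints lie over a fixed compact subset of $\T$. By Theorem \ref{B}, $0\le\ell\le C$ along all of them. They therefore stay in a compact set, on which $\ddot\ell\ge c>0$. This bounds their duration and proves the claim. The exponential map is thus a covering of the simply connected space $\T$, hence a bijection.

The flow in i) has Hamiltonian $\frac12s^{-2}H(X,sq)$, which converges smoothly to $\frac12\|q\|^2_{\WP}$. This proves i).

The flow in ii) has Hamiltonian $H^s=s^{-1}H(X,sq)$, which converges uniformly to $\|q\|_1$ by \eqref{eq:compare}. On each fibre, these functions are convex and the limit is differentiable away from $0$. Hence $H^s_q$ converges locally uniformly to $[\bar q/|q|]$. By \eqref{eq:hor} and Lemma \ref{lm:Gamma}, $H^s_x$ is locally uniformly bounded for $s\ge1$. So the orbits are locally equi-Lipschitz, and any limit $(X_t,q_t)$ has $\|q_t\|_1$ constant and $\dot X_t=[\bar q_t/|q_t|]$.

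An orbit segment of duration $t$ in $\{H=E\}$ is minimising and has $F_E$-length at least $Et$. By Theorem \ref{A}, its endpoints are at Teichm\"uller distance at least $Et/(E+\kappa)$. Letting $E\to\infty$, we see that $X_t$ is a unit speed Teichm\"uller geodesic. It is determined by its initial velocity, and $q_t$ is determined by $\dot X_t$ and $\|q_t\|_1$. This proves ii).
\end{proof}

\section{Ergodicity}\label{sec:erg}

Fix $E$ and a torsion-free subgroup $\Mod'$ of finite index in the mapping class group. It suffices to prove Theorem \ref{D} on the connected manifold $\cM=\{H=E\}/\Mod'$. The unit speed geodesic flow $\Psi_t$ is the Reeb flow of the contact form $\langle q,dx\rangle$, which also defines the Liouville measure.

Let $\mathcal C$ be the contact distribution. As $H_q=2\cK q$, it consists of the vectors for which $y$ and $G\xi$ are both $\cK$-orthogonal to $q$. Hence $Q=\cK(y,G\xi)$ has signature $(n-1,n-1)$ on $\mathcal C$. A time change modifies the linearised flow only by multiples of $V_H$. By Proposition \ref{prop:Q}, $d\Psi_t$ strictly increases $Q$ on non-zero vectors of $\mathcal C$, for $t>0$.

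\subsection{Estimates at infinity}
The Bergman metric of $\T$ is invariant and uniformly equivalent to the Teichm\"uller metric, and it has bounded geometry of all orders \cite{Yeu}. By the Bers embedding and Cauchy's estimates, it is uniformly controlled with all derivatives on the balls $\|\mu\|_\infty\le\frac12$ of the Ahlfors--Weill charts. We identify $\cM$ radially with its unit cotangent bundle and use the Sasaki norm $\|\cdot\|$.

Let $\varepsilon=e^{-d}$, where $d$ is the Teichm\"uller distance to a base point of $\T/\Mod'$. We call a quantity \emph{tame} if it is at most $C\varepsilon^{-C}$ for some constant $C$, which may depend on $\Sigma$, $\Mod'$ and $E$. The inverse of the injectivity radius of $\cM$ is tame, since in bounded curvature the injectivity radius decays at most exponentially with distance \cite{CGT}. So is the inverse of the hyperbolic systole of $X$, since lengths change by a factor at most $e^{2d}$.

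\begin{lemma}\label{lm:tail}
The Liouville measure of $\{\varepsilon<\delta\}$ is $O(\delta^c)$ for some $c>0$. In particular $\cM$ has finite measure.
\end{lemma}

\begin{proof}
By \eqref{eq:compare}, the measure lying over a subset of moduli space is at most a constant times the Bergman volume of that subset. The Deligne--Mumford compactification provides finitely many holomorphic orbifold charts $(\mathbb D^*)^k\times\mathbb D^{n/2-k}$ whose restrictions to smaller concentric polydiscs cover moduli space. The Teichm\"uller metric is the Kobayashi metric \cite{Roy}, so these charts are Lipschitz for the product Poincar\'e metrics. In each smaller polydisc, the points at Poincar\'e distance more than $R$ from a fixed point have Poincar\'e volume $O(e^{-cR})$.
\end{proof}

\begin{lemma}\label{lm:tame}
The first two derivatives of $\Psi_t$ are tame, uniformly for $|t|\le1$.
\end{lemma}

\begin{proof}
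We first show that all derivatives of the generator are tame. Work in the chart centred at $X$, with $\|\mu\|_\infty\le\frac12$ and bounded fibre coordinate. A covector is a differential $q=\varphi\,(dz+\mu\,d\bar z)^2$, where $\varphi$ is holomorphic in the coordinates of $T^*\T$. Its $L^1$-norm is bounded, so its supremum norm is tame by the mean value inequality and the systole bound. All derivatives of $\mu$ are bounded on the hyperbolic plane $\tilde X$. Cauchy's estimates in the coordinates and interior elliptic estimates on $\tilde X$ then make all derivatives of $q$ tame on a smaller ball.

Write the hyperbolic metric of $X$ as $e^{2u_0}|dz|^2$, and write $g=e^{2U}g_\mu$ with $g_\mu=e^{2u_0}|dz+\mu\,d\bar z|^2$. On $\tilde X$, the metrics $g_\mu$ have uniformly bounded geometry and are uniformly comparable to their conformal hyperbolic metrics. The Gauss equation is
\[
\Delta_{g_\mu}U=e^{2U}-|q|^2_{g_\mu}e^{-2U}+K_{g_\mu}.
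\]
The function $U$ is bounded below because $g$ dominates the hyperbolic metric, and $e^{2U}$ is tame by the maximum principle. The linearised operator is $\Delta_{g_\mu}-2(e^{2U}+|q|_{g_\mu}^2e^{-2U})$. Its inverse is bounded in the supremum norm by the maximum principle, and hence tame in H\"older norms by Schauder's estimates on $\tilde X$. Differentiating the equation repeatedly shows that all derivatives of $U$, and thus of $H$, are tame. Since $ZH>E$ on $\cM$, the implicit function theorem gives the same for the dual norm of $F_E$, and so for the generator of $\Psi_t$.

Next, \eqref{eq:K2} and the Cauchy--Schwarz inequality give
\[
\frac{\|p\|_1^2}{2(E+\kappa)}\le\cK(p,p)\le\|p\|_{\WP}^2\le C\varepsilon^{-C}\|p\|_1^2 .
\]
Together with Lemma \ref{lm:Gamma}, this shows that $|\cdot|_*$ and $\|\cdot\|$ agree up to tame factors. In bounded time $\varepsilon$ changes by a bounded factor. So the estimate in Proposition \ref{prop:Q} makes $d\Phi_t$ tame for bounded $t$. On $\mathcal C$, the map $d\Psi_t$ is some $d\Phi_{t'}$, with $|t'|\le|t|/E$, followed by the projection to $\mathcal C$ along the flow. This projection is tame, so $d\Psi_t$ is tame. The bound on $d^2\Psi_t$ follows by variation of constants.
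\end{proof}

We use the following form of the results of Katok and Strelcyn \cite[Parts I and II]{KSt}; see \cite[Section 3 and Appendix B]{BMW} for their application to flows.

\begin{teo}\label{thm:KSt}
Let a Riemannian manifold be open and dense in a compact metric space, and let $\varepsilon$ be the distance to its complement. Assume that the two distances agree on balls of radius a fixed multiple of $\varepsilon$, that the curvature and its derivatives are bounded, and that the inverse of the injectivity radius is tame. Let $\Psi_t$ be a smooth flow preserving a finite smooth measure and satisfying the conclusions of Lemmas \ref{lm:tail} and \ref{lm:tame}.

Then the Lyapunov exponents exist almost everywhere. Almost every point has local stable and unstable discs of measurable size, tangent to the corresponding Oseledets spaces and contracted exponentially in forward and backward time respectively. These families are absolutely continuous: a null set meets almost every leaf in a null set, and holonomy between transversals along the flow-saturated leaves preserves null sets.
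\end{teo}

To apply it, multiply our $\varepsilon$ by a constant so that it is $1$-Lipschitz. Give $\cM\cup\{\infty\}$ the distance $\min\{\operatorname{dist}(z,z'),\varepsilon(z)+\varepsilon(z')\}$, with $\infty$ at distance $\varepsilon(z)$ from $z$. This space is compact, and all the hypotheses hold.

\subsection{The Hopf argument}
The rest of the proof follows \cite{Woj,KB}. We give the details to show that only compact subsets of $\cM$ are involved.

\begin{proof}[Proof of Theorem \ref{D}]
Finiteness of the volume is Lemma \ref{lm:tail}. For each compact $K\subset\cM$ there are $c,c'>0$ such that
\begin{equation}\label{eq:cone}
Q(d\Psi_1v)-Q(v)\ge c\|v\|^2\ge c'|Q(v)|\qquad\text{for } v\in\mathcal C|_K .
\end{equation}

\emph{Exponents.} Almost every orbit visits some compact set with positive frequency at integer times. On a non-zero vertical vector of $\mathcal C$, the form $Q$ immediately becomes positive. By \eqref{eq:cone} it is then multiplied by at least $1+c'$ at each visit, so the vector has positive exponent. These vectors fill a space of dimension $n-1$. Hence there are $n-1$ positive exponents and, reversing time, $n-1$ negative ones.

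\emph{Size of stable discs.} A vector tangent to a stable manifold tends to zero under the flow. Evaluating at returns to a compact set shows that it lies in $\mathcal C$, and that $Q$ increases to $0$ along its orbit. Thus $-Q$ is a Riemannian metric on stable manifolds, which the flow contracts. Over a compact set, \eqref{eq:cone} shows that $-Q$ is uniformly comparable to $\|\cdot\|^2$ on these manifolds, and that $\Psi_1$ contracts it by a uniform factor.

Fix a compact set $K$. There are therefore $\delta>0$ and $\vartheta<1$ with the following property: a stable curve of $Q$-length at most $\delta$ starting in $K$ stays in the $1$-neighbourhood of $K$, and $\Psi_1$ multiplies its $Q$-length by at most $\vartheta$. Almost every $z\in K$ returns to $K$ at integer times $t_1<t_2<\cdots$ at which the size of the local stable disc is bounded below. Pull back the disc at time $t_j$. A curve in it that starts at $z$ and has $Q$-length at most $\delta$ is sent by $\Psi_{t_j}$ to a curve of $Q$-length at most $\vartheta^{j}\delta$. For large $j$ it cannot reach the boundary of the disc. Hence almost every point of $K$ has a stable disc of $Q$-radius $\delta$. The same holds for unstable discs.

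\emph{Local ergodicity.} Let $f$ be continuous with compact support. Its forward Birkhoff average $f^+$ is constant on flow-saturated stable manifolds, its backward average is constant on unstable manifolds, and the two agree almost everywhere.

Take a small flow box about any point of $\cM$, with transverse coordinates $(x_1,x_2)\in\R^{n-1}\times\R^{n-1}$ in which $Q=|dx_1|^2-|dx_2|^2$ at the centre. By the previous step, the unstable and stable discs of almost all points near the centre project to graphs of uniform size over $x_1$ and $x_2$ respectively. Their Lipschitz constants are uniformly less than $1$. So, near the centre, each flow-saturated stable disc crosses each unstable disc.

Let $z,z'$ be typical points near the centre. By absolute continuity, $f^+=f^+(z)$ almost everywhere on the unstable disc of $z$, almost all points of this disc have stable discs as above, and the same is true for $z'$. Holonomy along the flow-saturated stable discs sends a set of positive measure in the first unstable disc to a set of positive measure in the second. Indeed, after flowing forward it is a countable union of the local holonomies of Theorem \ref{thm:KSt}. Therefore $f^+(z)=f^+(z')$.

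Thus $f^+$ is almost everywhere constant near every point. As $\cM$ is connected, $f^+$ is almost everywhere constant, and the flow is ergodic.
\end{proof}

\section{Application to pseudo-Anosov classes}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{E}]
Let $d_E$ be the distance of $F_E$. By Theorem \ref{C}, the displacement $f(X)=d_E(X,\psi X)$ is a smooth function on $\T/\langle\psi\rangle$.

It is also proper, by Bers' argument \cite{Bers}. Indeed, by Theorem \ref{A}, a bound on $f$ bounds the Teichm\"uller displacement. Since $\psi$ is irreducible, this bounds the systole from below. Mumford's compactness theorem and proper discontinuity then show that a sublevel set is compact modulo the centraliser of $\psi$, in which $\langle\psi\rangle$ has finite index.

Use charts at $X$ and $\psi X$ that are related by $\psi$. Let $q_0$ and $q_1$ be the initial and final covectors, in $\{H=E\}$, of the geodesic from $X$ to $\psi X$. The first variation formula gives $df=q_1-q_0$. So the critical points of $f$ are the points of the invariant geodesics.

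At such a point, let $v_0$ and $v_1$ be the variations of the two ends of the orbit segment induced by $\xi\in T_X\T$. They are tangent to $\{H=E\}$, and $v_1=d\Phi_t(v_0)+cV_H$ for some $t>0$ and $c\in\R$. By equivariance, $\Gamma$ is the same at both ends. Hence
\[
\operatorname{Hess}f(\xi,\xi)=\langle\delta q_1-\delta q_0,\xi\rangle=Q(v_1)-Q(v_0).
\]
By Proposition \ref{prop:Q}, this is positive unless $\xi$ is tangent to the geodesic. The critical set of $f$ thus consists of circles, each a transversally non-degenerate local minimum. Their basins under a gradient flow are disjoint open sets that cover the connected manifold $\T/\langle\psi\rangle$. So there is exactly one circle, and $L_E(\psi)=\min f$.

The monotonicity statements follow from \eqref{eq:mono}, and the limit as $E\to\infty$ from Theorem \ref{A}. The same theorem shows that $L_E(\psi)/\sqrt E$ is at least the Weil--Petersson translation length. Conversely, it is at most the $F_E/\sqrt E$-length of any fixed path from a point to its image under $\psi$. As $E\to0$, this tends to the Weil--Petersson length of the path, which proves the remaining limit.
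\end{proof}

\end{document}
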